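\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sa}{\mathcal{S}}

\title{\bf Bayesian Adaptive Data Analysis with\\ Polylogarithmically Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adaptive data analysis asks how many observations are needed to estimate $k$ population means when each is chosen after seeing the earlier estimates. On a domain of size $e^d$, the worst-case answer is polynomial in $\min\{k,d\}$. The unconditional lower bounds, however, use an analyst who already knows the population. Elder (2016) asked what adaptivity costs when the analyst knows only a prior distribution, which the mechanism knows as well. In this paper, we show that the cost is polylogarithmic. For every prior, $O(\alpha^{-2}\log^7(d/\alpha)\log^2(k/\alpha))$ observations suffice to answer all $k$ queries to within $\alpha$ at any fixed confidence level. It follows that every fixed statistical query algorithm can be simulated with this many observations on every population, and that the hardness theorem of Nissim, Stemmer and Tsfadia (2023) for balanced adversaries has no information-theoretic analogue in polynomial dimension. The proof rests on a new inequality for the information that a fresh observation carries about a statistic that may depend arbitrarily on the sample. As a second application, we show that every unconditionally secure broadcast encryption scheme of constant rate that can revoke $r$ users needs keys $2^{\Omega(\sqrt r)}$ times as long as the message.
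\end{abstract}

\section{Introduction}\label{sec:intro}
Data sets are rarely used only once. A benchmark scores one model after another, and a cohort study is revisited as earlier findings suggest new hypotheses. Each new question then depends on the data through the previous answers, and guarantees designed for questions fixed in advance no longer apply. Adaptive data analysis, initiated by \citet{DFH15a} and \citet{HU14}, studies how much more data this reuse requires.

Formally, let $P$ be a distribution on a finite set $\X$ with $\log|\X|\le d$. A \emph{mechanism} holds $n$ independent observations from $P$. An \emph{analyst} submits queries $q_1,\ldots,q_k:\X\to[0,1]$ one at a time, and receives an answer $a_t$ before choosing $q_{t+1}$. Writing $q(P)=\sum_xq(x)P(x)$, the goal is
\begin{equation}\label{eq:goal}
\PP\Bigl(\max_{1\le t\le k}|a_t-q_t(P)|\le\alpha\Bigr)\ge1-\delta .
\end{equation}
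For queries fixed in advance, sample means achieve this with $n=O(\alpha^{-2}\log(k/\delta))$.

We briefly recall what is known for adaptive queries. Using differential privacy, \citet{BNS16} showed that $\widetilde O(\sqrt k/\alpha^2)$ observations suffice. They also obtained $\widetilde O(\sqrt d\log k/\alpha^3)$ from the private multiplicative weights method of \citet{HR10}. \citet{GLL26} recently improved the dependence on $\alpha$. The polynomial growth cannot be avoided in the worst case: by \citet{SU15}, who sharpened \citet{HU14}, constant accuracy requires $n=\Omega(\sqrt{\min\{k,d\}})$.

In these lower bounds the analyst knows $P$, and uses this knowledge to work out which observations the mechanism holds. Such an analyst has nothing to learn from the data. \citet{Elder16a} therefore proposed a Bayesian formulation in which $P$ is drawn from a prior known to both parties, and neither has further information. He asked whether the nonadaptive sample size can then be matched, and constructed priors that defeat a large family of mechanisms based on perturbing the posterior mean. \citet{Elder16b} gave positive results for priors with sub-Gaussian posteriors, such as the Dirichlet. \citet{NST23} studied the closely related \emph{balanced} model, in which the party that chooses $P$ cannot communicate with the analyst. Under public-key assumptions, they showed that no efficient mechanism can answer much more than $n^2$ queries. They also showed that attacks with the structure of the known ones imply key agreement. This leaves open whether some other attack defeats all mechanisms, efficient or not.

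In this paper, we show that no such attack exists unless the domain is enormous. For every prior, a number of observations polylogarithmic in $k$ and $d$ is enough (Theorem~\ref{thm:main}). The mechanism is a cascade of about $\log d$ multiplicative weights learners. Each starts from its own block of data and is corrected by the next one. Up to a small additive term, each needs at most half as many corrections as the one before it.

The halving comes from an information inequality (Theorem~\ref{thm:info}). It says that a fresh observation adds little to what the sample already knows about a statistic of small entropy, even one chosen after inspecting the sample. Its proof uses two known devices. One is to condition on further observations until a potential stops decreasing, as in the pinning lemma \citep{Montanari08,RT12}. The other is to adjoin conditionally independent copies of a variable, as in \citet{ZY98}. What is new is a way of interleaving them across many scales so that the costs of the scales add. The analysis of the cascade also borrows the mistake bound for multiplicative weights \citep{HR10}, the control of bias by mutual information \citep{RZ16}, and the description length argument of \citet{DFH15b}.

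\paragraph{Organization.} Section~\ref{sec:problem} states the problem and fixes notation. Section~\ref{sec:info} presents the information inequality. Section~\ref{sec:cascade} describes the mechanism and its guarantees, which Section~\ref{sec:compare} compares with earlier bounds. Section~\ref{sec:be} applies the inequality to broadcast encryption, and Section~\ref{sec:summary} lists some remaining questions. All proofs are in the supplement, whose sections and equations carry the prefixes ``A.'' and ``E.''.

\subsection{Problem Formulation}\label{sec:problem}
Let $\Pi$ be a prior on the distributions on $\X$. Draw $P\sim\Pi$ and, given $P$, draw $n$ independent observations from $P$. The mechanism may depend on $\Pi$ and has no computational restriction. An analyst is any rule that chooses $q_t$ from $a_1,\ldots,a_{t-1}$ and from private randomness independent of $P$ and the data. The analyst may know $\Pi$ and the mechanism, while the mechanism does not know the analyst. A mechanism is \emph{$(\alpha,\delta)$-accurate for $k$ queries} if \eqref{eq:goal} holds for every analyst, where the probability includes the draw of $P$. The question is the following.
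\begin{quote}
Does every prior admit an accurate mechanism whose sample size exceeds the nonadaptive one by only a polylogarithmic factor?
\end{quote}

\paragraph{Notation.} Logarithms are natural unless a base is shown. We write $H$ for entropy, $I$ for mutual information, and $X_{1:m}$ for $(X_1,\ldots,X_m)$, which is empty when $m=0$. The number $d$ satisfies $d\ge\max\{2,\log|\X|\}$. For a distribution $D$ and a real function $f$ on $\X$, put $\langle f,D\rangle=\sum_xf(x)D(x)$, and let $D[f]$ be the distribution proportional to $e^{f(x)}D(x)$. The symbol $\mathfrak C$ stands for an absolute constant.

\section{An Information Inequality for Reused Samples}\label{sec:info}
Let $P$ be random, and let $X,X_1,\ldots,X_n$ be independent draws from $P$. Think of $X_{1:n}$ as the sample, of $X$ as a fresh observation, and of $U$ as the record of an analysis. If $U$ is independent of all the observations given $P$, then exchangeability and the chain rule give
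\[
\sum_{m=0}^nI(X;U\mid X_{1:m})\le H(U).
\]
After some prefix of the sample, therefore, a fresh observation says little more about $U$. This argument fails when $U$ depends on the sample, because $X$ and $X_{m+1}$ are then no longer exchangeable given $U$. The next result shows that a version of the conclusion survives.

\begin{thm}\label{thm:info}
Let $P$ be a random distribution on a finite set and, given $P$, let $X,X_1,\ldots,X_n$ be independent with law $P$. Let $U$ take finitely many values, and suppose that $X$ is independent of $(U,X_{1:n})$ given $P$. Then, for every integer $L\ge0$,
\begin{equation}\label{eq:info}
\min_{0\le m\le n}I(X;U\mid X_{1:m})~\le~\frac{7L}{\sqrt n}\,H(U)+2^{-L}I(X;P).
\end{equation}
\end{thm}

The proof, in Section~\ref{app:info}, maintains $L$ nested summaries of $P$, each coarser than the last. If the summaries still carry much information about a fresh observation, we condition on one more sample point, which uses some of that information up. Otherwise, provided \eqref{eq:info} fails, some summary explains noticeably less of the dependence between $X$ and $U$ than the one before it, and we enlarge it at a controlled cost. Each enlargement increases what that summary knows about $U$, which can never exceed $H(U)$. Hence the process must stop.

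Some dependence on $I(X;P)$ is necessary. Let $P$ be determined by $2^{n+1}$ independent uniform strings, each of entropy $\ell$, and let an observation consist of a uniformly random set of indices together with the corresponding strings. With probability at least $1-e^{-2}$, some index is missing from all $n$ sample points. Let $U$ be the first such index and its string, or a null symbol if there is none. Then $I(X;U\mid X_{1:m})\ge0.4\ell$ for all $m\le n$, while $H(U)\le\ell+n+2$ and $I(X;P)=2^n\ell$. Thus, to make the left side of \eqref{eq:info} a small fraction of $H(U)$, one needs $n$ of order at least $\log(I(X;P)/H(U))$. Theorem~\ref{thm:info} shows that the square of this order is enough.

\section{A Cascade of Multiplicative Weights}\label{sec:cascade}
Given $\alpha,\delta\in(0,1/2]$, set
\begin{equation}\label{eq:param}
\begin{gathered}
L=\lceil\log_2d\rceil,\qquad\Lambda=\log(2k+1),\qquad g=\frac{\alpha}{2L+2},\qquad
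n_1=\biggl\lceil\Bigl(\frac{11L\Lambda}{g^2}\Bigr)^2\biggr\rceil,\\
B=\biggl\lceil\frac{3\log(n_1+1)+7}{g^2}\biggr\rceil,\qquad
n_2=\biggl\lceil\frac{2(B+1)\Lambda+2\log(1/\delta)}{g^2}\biggr\rceil .
\end{gathered}
\end{equation}
Algorithm~\ref{alg:cascade} has levels $0,\ldots,L+1$, and level $j$ sees the first $j$ blocks of the data. Each level $j\le L$ keeps a distribution $D_j$. When a query arrives, level $j$ tilts $D_j$ until it nearly agrees with the estimate of level $j+1$. The number of tilting steps is its \emph{correction}. Apart from its own blocks, level $j$ learns about the data only through its corrections.

\begin{algorithm}[htbp]
\DontPrintSemicolon
\KwIn{A prior $\Pi$, the parameters in \eqref{eq:param}, and $Ln_1+n_2$ observations.}
\KwOut{An answer to each query, unless the algorithm halts.}
Split the data into blocks $\Sa_1,\ldots,\Sa_L$ of size $n_1$ and a block $\Sa_{L+1}$ of size $n_2$. Let $\Sa_j^m$ be the first $m$ points of $\Sa_j$.\;
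Set $D_0=\E[P]$ and, for $1\le j\le L$,
\[D_j=\frac1{n_1+1}\sum_{m=0}^{n_1}\E[P\mid\Sa_{1:j-1},\Sa_j^m].\]\;
\For{$t=1,\ldots,k$}{
Receive $q_t$ and set $\mu_{L+1,t}=\E[q_t(P)\mid\Sa_{1:L+1}]$.\;
\For{$j=L,L-1,\ldots,0$}{
Let $b_{j,t}$ be the integer $b$ of least absolute value with $|q_t(D_j[4gbq_t])-\mu_{j+1,t}|\le g$. Replace $D_j$ by $D_j[4gb_{j,t}q_t]$.\;
If $j\ge1$, set $\mu_{j,t}=\E[q_t(P)\mid\Sa_{1:j},b_{j,1},\ldots,b_{j,t}]$.\;
}
If $\sum_{s\le t}|b_{L,s}|>B$, halt. Otherwise answer $a_t=q_t(D_0)$.\;
}
\caption{Multiplicative Weights Cascade}\label{alg:cascade}
\end{algorithm}

The conditional expectations in round $t$ are computed in the model in which the queries $q_1,\ldots,q_t$ are fixed in advance. They involve only variables that have already been defined, and they require no knowledge of the analyst. The correction $b_{j,t}$ exists and is unique by Proposition~\ref{prop:tilt}.

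\begin{thm}\label{thm:cascade}
For every prior and every analyst, Algorithm~\ref{alg:cascade} halts with probability at most $1/2$. The probability that it gives some answer with $|a_t-q_t(P)|>\alpha$ is at most $\delta$.
\end{thm}

The proof is in Section~\ref{app:cascade}. Given the first $j-1$ blocks, all the queries are determined by the corrections of level $j-1$, and so they have small entropy. Theorem~\ref{thm:info} then shows that block $j$ gives a good starting point for level $j$, although the queries depend on that block. It matters that each level is corrected towards a conditional expectation of the truth. A correction then points in the right direction on average, however inaccurate level $j+1$ may be. All levels can therefore use the same tolerance $g$, and their errors add instead of multiplying.

Two standard reductions give our main result. We restart on fresh data after a halt. We also group the observations into batches of size about $\alpha^{-2}$, so that Algorithm~\ref{alg:cascade} is needed only at constant accuracy.

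\begin{thm}\label{thm:main}
For all $k\ge1$ and $\alpha,\delta\in(0,1/2]$, and every prior $\Pi$, there is a deterministic mechanism that is $(\alpha,\delta)$-accurate for $k$ queries and uses at most
\begin{equation}\label{eq:main}
\frac{\mathfrak C}{\alpha^2}\,\log^7\Bigl(\frac d\alpha\Bigr)\log^2\Bigl(\frac k\alpha\Bigr)\log^2\Bigl(\frac1\delta\Bigr)
\end{equation}
observations.
\end{thm}

See Section~\ref{app:main} for the proof. Theorem~\ref{thm:main} also has a consequence that involves no prior. An algorithm in the statistical query model of \citet{Kearns98} is an analyst whose rule is known, and such a rule can be served on every population.

\begin{cor}\label{cor:sq}
Fix a possibly randomized analyst that asks $k$ queries with values in $\{0,1\}$. There is a randomized mechanism, depending on this analyst, that uses at most \eqref{eq:main} observations and satisfies \eqref{eq:goal} for every fixed distribution $P$ on $\X$.
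\end{cor}

This follows from a minimax argument, given in Section~\ref{app:sq}. Note that the answers are accurate along the path that the analyst actually follows, although there are exponentially many possible paths. A union bound over the paths would need a sample size linear in $k$.

\section{Comparison with Earlier Bounds}\label{sec:compare}
Table~\ref{tab:compare} summarizes the dependence on $k$ and $d$. Rows two and four show that the polynomial cost of adaptivity is due to the analyst's private knowledge of $P$. Rows three and four show that the barrier of \citet{NST23} is purely computational. Indeed, a balanced adversary specifies a prior, through the party that chooses $P$. If $d$ is polynomial in $n$ and $\alpha,\delta$ are fixed, Theorem~\ref{thm:main} answers $\exp(n^{1/2-o(1)})$ queries against this prior, whatever the structure of the attack.

\begin{table}[h]
\centering
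\caption{Sample size at constant accuracy and confidence. Rows two and three omit logarithmic factors. Row three holds under cryptographic assumptions, on a suitably large domain with $d$ polynomial in $n$.}\label{tab:compare}
\small
\begin{tabular}{llll}
\hline
Analyst & Mechanism & Sample size & Reference\\\hline
nonadaptive & sample mean & $O(\log k)$ & Hoeffding's inequality\\
knows $P$ & unrestricted & $\Theta(\sqrt{\min\{k,d\}})$ & \citet{BNS16},\\
&&& \citet{SU15}\\
knows $\Pi$ & efficient & $\Omega(\sqrt k)$ & \citet{NST23}\\
knows $\Pi$ & unrestricted & $O(\log^7d\,\log^2k)$ & Theorem~\ref{thm:main}\\\hline
\end{tabular}
\end{table}

Algorithm~\ref{alg:cascade} computes posterior means and is not efficient. By row three, no general mechanism with its guarantee can be efficient under those cryptographic assumptions.

\section{Key Size in Broadcast Encryption}\label{sec:be}
Theorem~\ref{thm:info} says that it is hard to tell a fresh observation something that the sample cannot work out. This is the task of broadcast encryption \citep{FN93}, with the sample playing the part of the revoked users.

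Consider $N$ users with keys $K_1,\ldots,K_N$. A \emph{one-time scheme revoking $r$ users with overhead $\rho$} specifies, for each $A\subseteq\{1,\ldots,N\}$ with $|A|\le r$, a message $M_A$ and a ciphertext $T_A$, jointly distributed with the keys. All these variables take finitely many values, and for some $\ell>0$,
\[
\begin{gathered}
H(M_A)=\ell,\qquad H(T_A)\le\rho\ell,\\
H(M_A\mid T_A,K_i)=0\ \text{ for }i\notin A,\qquad H\bigl(M_A\mid T_A,(K_i)_{i\in A}\bigr)=\ell .
\end{gathered}
\]
For $N=2r$, the basic scheme of \citet{FN93} has $\rho=1$ and keys of size $2^{O(r)}\ell$. \citet{BC94} showed that exponential keys are necessary when nothing is sent beyond the masked message. \citet{BMS96} studied how overhead can be traded for key size, and \citet{LS98} proved lower bounds for schemes in which users hold subsets of a common set of keys. The following bound makes no assumption on the structure of the scheme.

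\begin{thm}\label{thm:be}
If $N\ge2r$, every one-time scheme revoking $r$ users with overhead $\rho$ satisfies
\[
\frac1N\sum_{i=1}^NH(K_i)~\ge~\frac\ell8\cdot2^{\sqrt r/(28(\rho+1))}.
\]
\end{thm}

The proof is in Section~\ref{app:be}. The bound is proportional to $\ell$, so it cannot be avoided by amortizing over long messages.

\section{Summary and Future Directions}\label{sec:summary}
We have shown that an analyst with no private knowledge of the population can be served with only polylogarithmically more data than a nonadaptive one, for every prior. The main tool is an inequality that extends the chain rule bound for fresh samples to reused ones.

The exponents are unlikely to be optimal. We do not know whether the factor $L/\sqrt n$ in \eqref{eq:info} can be replaced by $O(L/n)$. This would reduce $\log^2(k/\alpha)$ to $\log(k/\alpha)$ in Theorem~\ref{thm:main}, as in the nonadaptive case. It would also replace $\sqrt r$ by $r$ in Theorem~\ref{thm:be}. Another question is which priors admit an efficient version of the cascade.

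\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{A.\arabic{section}}
\renewcommand{\theequation}{E.\arabic{equation}}
\begin{center}
\Large\bf Supplement to ``Bayesian Adaptive Data Analysis with Polylogarithmically Many Samples''
\end{center}
The proofs below use three auxiliary propositions, which are stated and proved in Section~\ref{app:props}.

\section{Proof of Theorem~\ref{thm:info}}\label{app:info}
Write $h=H(U)$, $\Delta=I(X;P)$ and $S_m=X_{1:m}$. Since $I(X;U)\le\min\{h,\Delta\}$, we may assume that $L\ge1$ and $h,\Delta>0$. Put $a=7Lh/\sqrt n$, and suppose for a contradiction that
\begin{equation}\label{eq:contra}
I(X;U\mid S_m)>a+2^{-L}\Delta\qquad\text{for all }0\le m\le n.
\end{equation}

\paragraph{States.} A \emph{state} consists of an integer $m\in\{0,\ldots,n\}$ and finitely valued random variables $Z_1,\ldots,Z_L$, on an extension of the probability space, such that
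\begin{itemize}
\item[(i)] $Z_{j+1}$ is a function of $Z_j$ for $1\le j<L$;
\item[(ii)] given $(P,S_m)$, the variable $Z_1$ is independent of $(U,X,X_{m+1},\ldots,X_n)$.
\end{itemize}
By (ii), $X$ is independent of $(U,S_n,Z_1)$ given $P$. Set $Z_0=(P,Z_1)$ and, for $0\le j\le L$,
\[
w_j=2^jI(X;Z_j\mid S_m),\qquad u_j=I(X;U\mid Z_j,S_m).
\]
Then $w_0=I(X;P\mid S_m)\le\Delta$ and $u_0=0$. We track two potentials,
\[
\Psi=\sum_{j=1}^L2^jI(P;Z_j\mid S_m)\ge0,\qquad R=\sum_{j=1}^LI(U;Z_j,S_m)\le Lh .
\]
Start with $m=0$ and all $Z_j$ constant, so that $\Psi=R=0$. From any state with $m<n$ we make one of two moves.

\paragraph{Move 1: $\sum_{j=1}^Lw_j>\Delta$.} Replace $m$ by $m+1$. Conditions (i) and (ii) still hold, and $R$ does not decrease. By (ii), $(P,S_m,Z_j,X_{m+1})$ has the same law as $(P,S_m,Z_j,X)$. In particular, $X_{m+1}$ is independent of $Z_j$ given $(P,S_m)$. Hence
\begin{align*}
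I(P;Z_j\mid S_{m+1})&=I(P,X_{m+1};Z_j\mid S_m)-I(X_{m+1};Z_j\mid S_m)\\
&=I(P;Z_j\mid S_m)-I(X;Z_j\mid S_m).
\end{align*}
Thus $\Psi$ decreases by $\sum_{j=1}^Lw_j>\Delta$.

\paragraph{Move 2: $\sum_{j=1}^Lw_j\le\Delta$.} In this case $I(X;Z_L\mid S_m)\le2^{-L}\Delta$. Since $I(X;U\mid S_m)\le I(X;Z_L\mid S_m)+u_L$, assumption \eqref{eq:contra} gives $u_L>a$. The differences $\gamma_j=u_j-u_{j-1}$ sum to $u_L$. The Cauchy--Schwarz inequality and the bound $\sum_{j=0}^{L-1}w_j\le2\Delta$ now give
\[
\sum_{j=1}^L\max\{\gamma_j,0\}^2~>~\frac{a^2}L~\ge~\sum_{j=1}^L\frac{a^2}{3L}\Bigl(\frac{w_{j-1}}\Delta+\frac1L\Bigr).
\]
For some $j$ the term on the left exceeds the term on the right, and then
\begin{equation}\label{eq:choice}
\gamma_j\ge\frac a{\sqrt3L}\qquad\text{and}\qquad w_{j-1}\le\frac{3L\Delta}{a^2}\gamma_j^2 .
\end{equation}
Draw $X'$ from $P$, independently of all other variables given $P$. It has the same joint law with $(U,Z_0,S_m)$ as $X$ does. Put $Y=Z_{j-1}$ and $K=(Z_j,S_m)$. Because $Z_j$ is a function of $Z_{j-1}$,
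\[
I(X';U\mid K)-I(X';U\mid Y,K)=\gamma_j,\qquad I(X';Y\mid K)\le2^{-(j-1)}w_{j-1}.
\]
Proposition~\ref{prop:extract} provides a finitely valued $C$, generated from $(X',Y,K)$ with independent randomness, such that
\[
I(U;C\mid K)\ge\frac{\gamma_j}2,\qquad H(C)\le\frac{2^{2-j}h\,w_{j-1}}{\gamma_j}.
\]
Replace $Z_i$ by $(Z_i,C)$ for $1\le i\le j$, and leave $m$ and the other variables unchanged. Condition (i) is preserved. So is (ii), because $C$ is generated from $(P,S_m,Z_1)$ with independent randomness. No term of $R$ decreases, and its $j$th term increases by $I(U;C\mid K)$. Using primes for the new potentials, we get
\begin{equation}\label{eq:Rgain}
R'-R\ge\frac{\gamma_j}2\ge\frac a{2\sqrt3L}.
\end{equation}
Moreover, by \eqref{eq:choice},
\begin{equation}\label{eq:Psigain}
\Psi'-\Psi\le\sum_{i=1}^j2^iH(C)\le\frac{8h\,w_{j-1}}{\gamma_j}\le\frac{24hL\Delta}{a^2}\gamma_j\le\frac{48hL\Delta}{a^2}(R'-R).
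\end{equation}

\paragraph{Counting the moves.} The potential $R$ never decreases and never exceeds $Lh$. By \eqref{eq:Psigain}, any number of moves therefore adds at most $48h^2L^2\Delta/a^2=(48/49)n\Delta$ to $\Psi$ in total. Each use of Move 1 removes more than $\Delta$, and $\Psi\ge0$. So $m$, which counts the uses of Move 1, always stays below $n$. It follows that a further move is always available, and that Move 2 is used infinitely often. This contradicts \eqref{eq:Rgain} and $R\le Lh$. \qed

\section{Proof of Theorem~\ref{thm:cascade}}\label{app:cascade}
The algorithm does not depend on the analyst. We may therefore condition on the analyst's randomness and assume that the analyst is deterministic. For the analysis, run all $k$ rounds and ignore the instruction to halt. Every variable of the algorithm is a function of the data, and so takes finitely many values. Let $X$ be a fresh draw from $P$. Write $D_{j,t}$ for the value of $D_j$ after round $t$, and put
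\[
b_j=(b_{j,1},\ldots,b_{j,k}),\qquad N_j=\E\|b_j\|_1\qquad(0\le j\le L).
\]
The support of $D_j$ does not change, and it contains the support of $P$ almost surely, because $D_{j,0}$ is an average of conditional expectations of $P$. It is also determined by $\Sa_{1:j}$. Hence $\mu_{j+1,t}$ lies between the minimum and the maximum of $q_t$ on this support, as Proposition~\ref{prop:tilt} requires.

\paragraph{Step 1: what each level knows.} For $0\le j\le L$ let $\F_{j,t}=\sigma(\Sa_{1:j},b_{j,1},\ldots,b_{j,t})$, and let $\F_{L+1,t}=\sigma(\Sa_{1:L+1})$. We claim that
\begin{itemize}
\item[(a)] $a_1,\ldots,a_{t-1}$ and $q_1,\ldots,q_t$ are $\F_{0,t-1}$-measurable;
\item[(b)] $\F_{j,t}\subseteq\F_{j+1,t}$ for $0\le j\le L$;
\item[(c)] $\mu_{j,t}=\E[q_t(P)\mid\F_{j,t}]$ for $1\le j\le L+1$, under the law of the adaptive interaction.
\end{itemize}
Claim (a) follows by induction, since $D_{0,0}$ is not random and $D_0$ is updated using only the queries and $b_0$. Claim (b) also follows by induction on $t$. The correction $b_{j,t}$ is a function of $D_{j,t-1}$, $q_t$ and $\mu_{j+1,t}$. The first two are $\F_{j,t-1}$-measurable, and the third is a function of the queries and of the variables that generate $\F_{j+1,t}$.

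Claim (c) is clear for $j=L+1$. For $j\le L$, fix an atom $E$ of $\F_{j,t}$ of positive probability. By (a) and (b), it determines $q_1,\ldots,q_t$ and $a_1,\ldots,a_{t-1}$. Consider a second run on the same data with these queries fixed in advance. Let $E'$ be the event that $(\Sa_{1:j},b_{j,1},\ldots,b_{j,t})$ takes, in the second run, the value that defines $E$. The two runs agree on $E$, so $E\subseteq E'$. Claims (a) and (b) also apply to the second run, so its first $t-1$ answers are constant on $E'$ and equal to those on $E$. On $E'$ the adaptive analyst therefore asks the same queries, round by round, and so $E'\subseteq E$. This proves (c).

\paragraph{Step 2: corrections make progress.} Fix $0\le j\le L$ and let $f_j=4g\sum_{t=1}^kb_{j,t}q_t$. The normalizing constants of the successive tilts multiply to $\langle e^{f_j},D_{j,0}\rangle$. Proposition~\ref{prop:tilt} thus gives
\[
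\log\langle e^{f_j},D_{j,0}\rangle\le4g\sum_{t=1}^kb_{j,t}\mu_{j+1,t}-2g^2\|b_j\|_1 .
\]
By (b) and (c), $\E[b_{j,t}\mu_{j+1,t}]=\E[b_{j,t}q_t(P)]=\E[b_{j,t}q_t(X)]$. Therefore
\begin{equation}\label{eq:progress}
2g^2N_j\le\E f_j(X)-\E\log\langle e^{f_j},D_{j,0}\rangle .
\end{equation}

\paragraph{Step 3: the number of corrections halves.} We use the Donsker--Varadhan inequality $\langle f,Q\rangle-\log\langle e^f,D\rangle\le\mathrm{KL}(Q\|D)$. At level $0$, the function $f_0$ is determined by $b_0$, and $D_{0,0}$ is the law of $X$. Taking $Q$ to be the law of $X$ given $b_0$, we get
\begin{equation}\label{eq:level0}
2g^2N_0\le I(X;b_0)\le d .
\end{equation}

Now let $1\le j\le L$ and $U=(b_{j-1},b_j)$. Condition on $\Sa_{1:j-1}=s$, and mark quantities computed under this conditioning with the subscript $s$. By (a) and (b), $f_j$ is now a function of $U$. Given $P$, the points of $\Sa_j$ are still independent with law $P$, and $X$ is independent of $(U,\Sa_j)$. Also $2^{-L}I_s(X;P)\le2^{-L}d\le1$. Theorem~\ref{thm:info} yields $m=m(s)\le n_1$ with
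\[
I_s(X;U\mid\Sa_j^m)\le\frac{7L}{\sqrt{n_1}}H_s(U)+1 .
\]
Let $D=\E_s[P\mid\Sa_j^m]$, which is the conditional law of $X$ given $\Sa_j^m$. By construction, $D_{j,0}\ge D/(n_1+1)$ pointwise. Taking $Q$ to be the conditional law of $X$ given $(U,\Sa_j^m)$, we obtain
\[
\E_sf_j(X)-\E_s\log\langle e^{f_j},D_{j,0}\rangle\le\log(n_1+1)+I_s(X;U\mid\Sa_j^m).
\]
Average over $s$. Proposition~\ref{prop:entropy} gives $H(U\mid\Sa_{1:j-1})\le\Lambda(N_{j-1}+N_j)+2$. The choice of $n_1$ gives $7L\Lambda/\sqrt{n_1}\le2g^2/3$, and hence also $14L/\sqrt{n_1}\le1$. Together with \eqref{eq:progress}, these bounds show that
\[
2g^2N_j\le\frac{2g^2}3(N_{j-1}+N_j)+\log(n_1+1)+2 .
\]
Since $N_j$ is finite, this rearranges to $N_j\le N_{j-1}/2+3\{\log(n_1+1)+2\}/(4g^2)$. Iterating from \eqref{eq:level0},
\[
N_L\le\frac{2^{-L}d}{2g^2}+\frac{3\{\log(n_1+1)+2\}}{2g^2}\le\frac B2 .
\]
The algorithm halts only if $\|b_L\|_1>B$. By Markov's inequality, this has probability at most $1/2$.

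\paragraph{Step 4: adjacent levels agree.} For $0\le j\le L$ we have $|q_t(D_{j,t})-\mu_{j+1,t}|\le g$, and $q_t(D_{j,t})$ is $\F_{j,t}$-measurable. For $j\ge1$, (b) and (c) give $\mu_{j,t}=\E[\mu_{j+1,t}\mid\F_{j,t}]$. Hence $|q_t(D_{j,t})-\mu_{j,t}|\le g$, and so $|\mu_{j,t}-\mu_{j+1,t}|\le2g$. Adding up over the levels,
\begin{equation}\label{eq:agree}
|a_t-\mu_{L+1,t}|\le(2L+1)g .
\end{equation}

\paragraph{Step 5: the last level is accurate.} Condition on $\Sa_{1:L}$. The query $q_t$ is then determined by $(b_{L,1},\ldots,b_{L,t-1})$. If $q_t$ is answered, this integer vector has $\ell_1$ norm at most $B$, so it is a sum of $B$ vectors, each of which is zero or a signed unit vector. All answered queries therefore belong to a fixed family of at most $k(2k+1)^B$ functions.

Fix $q$ in this family, and let $\xi$ be the mean of $q$ over $\Sa_{L+1}$ minus $q(P)$. Hoeffding's lemma gives $\E e^{\lambda\xi}\le e^{\lambda^2/(8n_2)}$ for all real $\lambda$. The error of the posterior mean is
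\[
\zeta=\E[q(P)\mid\Sa_{1:L+1}]-q(P)=\xi-\E[\xi\mid\Sa_{1:L+1}].
\]
By the Cauchy--Schwarz and Jensen inequalities,
\[
\E e^{\lambda\zeta}\le\bigl(\E e^{2\lambda\xi}\,\E e^{-2\lambda\xi}\bigr)^{1/2}\le e^{\lambda^2/(2n_2)},
\]
so $\PP(|\zeta|>g)\le2e^{-n_2g^2/2}$. Hence, outside an event of probability at most $(2k+1)^{B+1}e^{-n_2g^2/2}\le\delta$, every answered query has $|\mu_{L+1,t}-q_t(P)|\le g$. With \eqref{eq:agree}, this gives $|a_t-q_t(P)|\le(2L+2)g=\alpha$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
\paragraph{Restarting.} Let $J=\lceil\log_2(2/\delta)\rceil$. Reserve disjoint data for $J$ runs of Algorithm~\ref{alg:cascade}, each with accuracy $1/4$ and error probability $\delta/(2J)$. When a run halts, pass the pending query to the next run, whose prior is the posterior of $P$ given the data of all earlier runs. If all runs halt, answer $0$ from then on.

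Fix the analyst's randomness. The data of the earlier runs determine the interaction up to the restart. Conditionally on these data, the next run has the correct prior and faces a deterministic analyst with at most $k$ queries left, so Theorem~\ref{thm:cascade} applies. The probability that all runs halt is at most $2^{-J}\le\delta/2$, and the probability that some run gives an inaccurate answer is at most $\delta/2$.

At accuracy $1/4$ we have $1/g=O(L)$. Thus $n_1=O(L^6\Lambda^2)$, $B=O(L^3\Lambda)$ and $n_2=O(L^5\Lambda^2+L^2\log(J/\delta))$. We obtain a $(1/4,\delta)$-accurate mechanism whose sample size is
\begin{equation}\label{eq:const}
J(Ln_1+n_2)=O\bigl(\log^7d\,\log^2(2k)\,\log^2(1/\delta)\bigr).
\end{equation}

\paragraph{Batching.} Let $v=\lceil4/\alpha^2\rceil$. Group the data into batches of size $v$, and regard each batch as one observation from $P^{\otimes v}$ on $\X^v$. Run the mechanism just constructed on the batches, with the induced prior, with $vd$ in place of $d$, and with $k\lceil\log_2(1/\alpha)\rceil$ in place of $k$.

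To answer a query $q$, perform $\lceil\log_2(1/\alpha)\rceil$ steps of bisection on $[0,1]$. At the midpoint $\theta$, submit the query
\[
Q(x_1,\ldots,x_v)=\mathbf 1\Bigl\{\frac1v\sum_{i=1}^vq(x_i)\ge\theta\Bigr\}.
\]
Keep the upper half if the answer is at least $1/2$, and the lower half otherwise. Return the midpoint of the final interval. The analyst and the bisection together form an analyst for the batched problem. So, with probability at least $1-\delta$, all the submitted queries are answered to within $1/4$.

On this event, keeping the upper half implies $Q(P^{\otimes v})\ge1/4>e^{-v\alpha^2/2}$, and hence $q(P)>\theta-\alpha/2$ by Hoeffding's inequality. Likewise, keeping the lower half implies $q(P)<\theta+\alpha/2$. Thus $q(P)$ is within $\alpha/2$ of the final interval. This interval has length at most $\alpha$, so its midpoint is within $\alpha$ of $q(P)$. Substituting the new parameters in \eqref{eq:const} and multiplying by $v$ gives \eqref{eq:main}. \qed

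\section{Proof of Corollary~\ref{cor:sq}}\label{app:sq}
The mechanisms of Section~\ref{app:main} have a sample size and a finite grid of possible answers that do not depend on the prior. There are finitely many $\{0,1\}$-valued queries. Hence the set $\mathcal M$ of deterministic mechanisms for $k$ such queries, with this sample size and this grid, is finite. Let $e_P\in\mathbb R^{\mathcal M}$ list their probabilities of making an error larger than $\alpha$, against the given analyst, when the population is $P$.

By Theorem~\ref{thm:main}, applied to finitely supported priors, the convex hull of the vectors $e_P$ does not meet the open convex set $(\delta,\infty)^{\mathcal M}$. A separating hyperplane has a nonnegative normal vector, which we scale to a probability vector $\pi$. Then $\sum_{M\in\mathcal M}\pi(M)e_P(M)\le\delta$ for every $P$. Draw the mechanism from $\pi$. \qed

\section{Proof of Theorem~\ref{thm:be}}\label{app:be}
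Let $\kappa=N^{-1}\sum_iH(K_i)$. Replace the scheme by the product of $t$ independent copies, which multiplies all its entropies by $t$. Let $P$ be the uniform distribution on the $N$ pairs $(i,K_i)$. It is random, and it determines the keys. Draw indices $i_0,i_1,\ldots,i_r$ uniformly and independently of each other and of the keys, and put $X=(i_0,K_{i_0})$ and $X_j=(i_j,K_{i_j})$. Let $A=\{i_1,\ldots,i_r\}$, draw $(T,M)$ from the conditional law of $(T_A,M_A)$ given the keys, and set $U=(A,T,M)$. The hypotheses of Theorem~\ref{thm:info} hold with $n=r$, and
\[
I(X;P)\le t\kappa,\qquad H(U)\le r\log N+t(\rho+1)\ell .
\]
For $m\le r$, the points $X_{1:m}$ contain only keys of revoked users, so $H(M\mid A,T,X_{1:m})=t\ell$. The user $i_0$ can decrypt unless $i_0\in A$, which has probability at most $r/N\le1/2$. Therefore
\[
I(X;U\mid X_{1:m})\ge I(X;M\mid A,T,X_{1:m})\ge t\ell/2 .
\]
Apply Theorem~\ref{thm:info}, divide by $t$, and let $t\to\infty$. For every integer $L\ge0$ this gives
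\[
\frac\ell2\le\frac{7L(\rho+1)\ell}{\sqrt r}+2^{-L}\kappa .
\]
With $L=\lfloor\sqrt r/(28(\rho+1))\rfloor$, the first term on the right is at most $\ell/4$. Hence $\kappa\ge2^L\ell/4$, and the theorem follows. \qed

\section{Auxiliary Propositions}\label{app:props}
\begin{prop}\label{prop:extract}
Let $X$ and $U$ take finitely many values, and let $Y$ and $K$ take values in standard Borel spaces. Suppose that $\gamma=I(X;U\mid K)-I(X;U\mid Y,K)>0$. Then there is a finitely valued $C$, generated from $(X,Y,K)$ with independent randomness, such that
\[
I(U;C\mid K)\ge\frac\gamma2\qquad\text{and}\qquad H(C)\le\frac{2H(U)\,I(X;Y\mid K)}\gamma .
\]
\end{prop}
\begin{proof}
Using independent randomness, draw $U_1,U_2,\ldots$ independently from the conditional law of $U$ given $(X,Y,K)$. Put $\phi_s=I(X;Y\mid K,U_{1:s})$, so that $0\le\phi_s\le H(X)$. Let $s\ge0$ be the first index with $\phi_s-\phi_{s+1}\le\gamma/2$. Then $s\le2\phi_0/\gamma$, and $C=U_{1:s}$ satisfies the entropy bound.

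The vector $(X,Y,K,C,U)$ has the same law as $(X,Y,K,C,U_{s+1})$. Expanding $I(X;Y,U\mid K,C)$ by the chain rule in both orders gives
\[
I(X;U\mid K,C)-I(X;U\mid Y,K,C)=\phi_s-\phi_{s+1}\le\gamma/2 .
\]
Since $C$ is independent of $U$ given $(X,Y,K)$,
\[
I(X;U\mid Y,K,C)\le I(X,C;U\mid Y,K)=I(X;U\mid Y,K).
\]
Consequently,
\[
I(X;U\mid K)\le I(U;C\mid K)+I(X;U\mid K,C)\le I(U;C\mid K)+\frac\gamma2+I(X;U\mid Y,K),
\]
which rearranges to $I(U;C\mid K)\ge\gamma/2$.
\end{proof}

\begin{prop}\label{prop:tilt}
Let $D$ be a distribution on $\X$, let $q:\X\to[0,1]$ and $g>0$, and let $\mu$ lie between the minimum and the maximum of $q$ on the support of $D$. There is a unique integer $b$ of least absolute value with $|q(D[4gbq])-\mu|\le g$, and it satisfies
\[
\log\langle e^{4gbq},D\rangle\le4gb\mu-2g^2|b| .
\]
\end{prop}
\begin{proof}
If $|q(D)-\mu|\le g$, then $b=0$ and there is nothing to prove. Replacing $(q,\mu)$ by $(1-q,1-\mu)$ if necessary, we may suppose that $q(D)<\mu-g$. The derivative of $\lambda\mapsto q(D[\lambda q])$ is the variance of $q$ under $D[\lambda q]$, which lies in $[0,1/4]$. Hence $y_i=q(D[4giq])$ is nondecreasing in $i$, with increments at most $g$. It tends to the maximum of $q$ on the support of $D$. So $b$ is the first $i>0$ with $y_i\ge\mu-g$. By Hoeffding's lemma,
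\[
\log\langle e^{4gbq},D\rangle=\sum_{i=0}^{b-1}\log\langle e^{4gq},D[4giq]\rangle\le\sum_{i=0}^{b-1}(4gy_i+2g^2)\le b(4g\mu-2g^2).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:entropy}
A finitely valued random vector $b\in\mathbb Z^k$ satisfies $H(b)\le\log(2k+1)\,\E\|b\|_1+1$.
\end{prop}
\begin{proof}
Since $\sum_{i\in\mathbb Z}(2k+1)^{-|i|}=1+1/k$, the function $p(z)=(1+1/k)^{-k}(2k+1)^{-\|z\|_1}$ is a probability mass function on $\mathbb Z^k$. Now use $H(b)\le\E\log(1/p(b))$ and $k\log(1+1/k)\le1$.
\end{proof}

\end{document}
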